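\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[NONDEGENERATE DIFFUSIONS IN HILBERT SPACES]
{{\bf THE THEOREMS OF STROOCK-VARADHAN}\\
{\bf AND KRYLOV IN HILBERT SPACES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study It\^o equations in a Hilbert space which arise from a symmetric Ornstein-Uhlenbeck equation when the noise is given a state dependent, uniformly elliptic covariance $a$. We prove that the martingale problem is well posed for every initial point if $a$ is continuous in the Hilbert-Schmidt norm. This extends the theorem of Stroock and Varadhan to infinite dimensions, with no modulus of continuity required. No weaker Schatten norm will do: for the heat equation we construct arbitrarily small H\"older continuous perturbations of the identity for which uniqueness in law fails. We prove also a dimension free entropy inequality which plays the role of Krylov's estimate. It implies that if $a$ is Borel and $a-I$ is bounded in the Hilbert-Schmidt norm, then solutions exist and, at almost every time, have densities with respect to the Ornstein-Uhlenbeck transition measure. If the bound is less than one, the solution is unique in law.
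\end{abstract}
\maketitle
\tableofcontents

\section{INTRODUCTION}
Let $H$ be a separable real Hilbert space. On a finite interval $[0,T]$ we study the equation
\begin{equation}\label{eq}
\left\{\begin{array}{l}
dX=AX\,dt+Q^{1/2}a^{1/2}(t,X)\,dW,\\
X_0=x\in H.\end{array}\right.
\end{equation}
Here $A$ is the generator of a $C_0$-semigroup $(S(t))$, the operator $Q$ is bounded and nonnegative, and $W$ is a cylindrical Wiener process. The values of $a$ are selfadjoint operators, uniformly bounded and uniformly positive. For $a=I$ the solution is the Ornstein-Uhlenbeck process, whose law at time $t$ is $N(S(t)x,Q_t)$ with
\[Q_t=\int_0^tS(s)QS^*(s)\,ds.\]
For $H=\mathbb R^d$ and invertible $Q$ the theory of (\ref{eq}) rests on two results. Stroock and Varadhan \cite{SV} proved uniqueness in law for continuous $a$. Krylov \cite{Kr} proved that for Borel $a$ a solution exists and has a density at almost every time. Both proofs use Lebesgue measure and $L^p$ estimates with $p$ comparable to $d$. The problem of finding their counterparts for $\dim H=\infty$ has, to our knowledge, remained open.

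We solve this problem when the underlying Ornstein-Uhlenbeck process is symmetric. Both theorems remain true if the variation of $a$ is measured in the Hilbert-Schmidt norm. Uniqueness and absolute continuity both fail for every weaker Schatten norm.

The starting point is an idea of Chojnowska-Michalik and Goldys \cite{CG}. They showed that the Ornstein-Uhlenbeck semigroup is symmetric exactly when $S_Q(t)=Q^{-1/2}S(t)Q^{1/2}$ is a semigroup of selfadjoint contractions. They showed also that its generator then controls the Hilbert-Schmidt norm of $Q^{1/2}D^2\phi\,Q^{1/2}$. This is the norm needed to absorb the term $\tr((a-I)Q^{1/2}D^2\phi\,Q^{1/2})$. However, their estimate is integrated against the invariant measure. A solution of (\ref{eq}) need not have a density with respect to that measure, and Girsanov's theorem does not apply to a change of covariance. We therefore use the Gaussian law at time $t$ as a moving reference measure. If $-\Lambda$ generates $(S_Q(t))$, then in the coordinates $Q^{-1/2}x$ the inverse covariance of this law is at most a multiple of $t^{-1}+2\Lambda$. In each of our estimates the term $\Lambda$ is absorbed by the dissipation of the equation and the term $t^{-1}$ by a weight in time.

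The uniqueness theorems known to us for a state dependent covariance in infinite dimensions require at least H\"older continuity. The closest one is due to Zambotti \cite{Z}, who treats H\"older continuous trace class perturbations by Schauder estimates, see also \cite{CD}. Athreya, Bass, Gordina and Perkins \cite{ABGP} and Bass and Perkins \cite{BP} combine H\"older continuity with conditions on the matrix entries of $a$. Han \cite{H1} obtained uniqueness for equations of heat type with H\"older exponent greater than $3/4$, and the recent preprint \cite{H2} treats the whole H\"older range for the stochastic heat equation. These results cover some coefficients which are not Hilbert-Schmidt perturbations of a constant, so they are not contained in ours. For regularity of invariant measures under smoothness assumptions on $a$ see \cite{BKR}. Equations with additive noise and irregular drift are studied in \cite{DFPR} and \cite{ABGS}. The first of these papers already uses the domain theorem of \cite{CG} to prove uniqueness.

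The paper is organized as follows. Section 2 sets up the martingale problem and its finite dimensional approximation.

In Section 3 we show that an arbitrary It\^o process of the form (\ref{eq}), with adapted covariance $a_t\ge\kappa I$, satisfies
\[\int_0^T\Ent\big(\operatorname{law}(X_t)\,\big|\,N(S(t)x,Q_t)\big)\frac{dt}{\sqrt t}\le\frac1\kappa\int_0^T\E\|a_t-I\|_{HS}^2\frac{dt}{\sqrt t},\]
where $\Ent$ is the relative entropy. Existence of solutions for Borel coefficients follows.

Section 4 contains the main result: (\ref{eq}) is well posed in law for every $x$ if $a$ is continuous in the Hilbert-Schmidt norm. We prove the same for Borel $a$ with $\sup\|a-I\|_{HS}<1$.

In Section 5 we take $Q=I$ and $A$ with eigenvalues $-k^2$. For $2<p\le\infty$ and $\beta<\frac12-\frac1p$ we construct a coefficient which is $\beta$-H\"older continuous in the Schatten norm of order $p$ and for which uniqueness in law fails.

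In Section 6 the results are applied to heat equations with a merely continuous, or Borel, multiplicative noise term.

We close this section with the assumptions, which are in force throughout.
\begin{hypothesis}\label{H}
(i) $Q$ is injective and there is a $C_0$-semigroup $(S_Q(t))$ of selfadjoint contractions on $H$ such that $S(t)Q^{1/2}=Q^{1/2}S_Q(t)$.
\par\noindent
(ii) For some $\delta\in(0,\frac12)$ we have $\int_0^Tt^{-2\delta}\|S(t)Q^{1/2}\|_{HS}^2\,dt<\infty$.
\par\noindent
(iii) The function $a:[0,T]\times H\to\mathcal L(H)$ is bounded and strongly Borel, and $a=a^*\ge\kappa I$ for some $\kappa\in(0,1]$.
\end{hypothesis}
By Theorem 2.7 of \cite{CG}, condition (i) holds whenever the Ornstein-Uhlenbeck process is reversible with respect to a nondegenerate measure $N(0,Q_\infty)$. We do not need an invariant measure. For instance, (i) and (ii) hold for $A=0$ and any injective $Q$ of trace class.

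\section{MARTINGALE SOLUTIONS}
\subsection{The Martingale Problem}
Let $X$ be the coordinate process on $\Omega=C([0,T];H)$ and $(\mathcal F_t)$ its filtration. We denote by $\mathcal M_a(s,x)$ the set of probability measures on $\Omega$ under which $X_t=x$ for $t\le s$ and, for every $e\in\dom(A^*)$,
\[M^e_t=\la X_t-x,e\ra-\int_s^t\la X_r,A^*e\ra\,dr,\quad t\ge s,\]
is a martingale with quadratic variation $\int_s^t\la a(r,X_r)Q^{1/2}e,Q^{1/2}e\ra\,dr$. These measures are exactly the laws of mild solutions started from $x$ at time $s$, see \cite{DZ} and \cite{Ku}.

We will use three standard facts. Their proofs in Sections 6.1 and 6.2 of \cite{SV} need only that $\Omega$ is Polish and that the problem is defined by countably many martingales. Here it suffices to take $e$ in a countable core of $A^*$.
\par\noindent
(M1) If $P\in\mathcal M_a(s,x)$ and $\tau\ge s$ is a stopping time, then the conditional law of $X_{\cdot\vee\tau}$ given $\mathcal F_\tau$ belongs a.s. to $\mathcal M_a(\tau,X_\tau)$.
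\par\noindent
(M2) Let $a=a'$ on $[0,T]\times V$ with $V$ open, and let $P'_{r,y}\in\mathcal M_{a'}(r,y)$ be a Borel family. If we follow $P\in\mathcal M_a(s,x)$ up to the exit time $\tau$ from $V$ and $P'_{\tau,X_\tau}$ afterwards, we obtain an element of $\mathcal M_{a'}(s,x)$.
\par\noindent
(M3) If for every $(s,x)$ all elements of $\mathcal M_a(s,x)$ have the same one-time marginals, then each of these sets has at most one element.

For a bounded progressively measurable $\mathcal L(H)$-valued process $\sigma$, on any filtered space, put
\[Y^\sigma_t=\int_0^tS(t-s)Q^{1/2}\sigma_s\,dW_s.\]
The next two lemmas adapt the compactness method of \cite{GG}.
\begin{lemma}\label{tight}
For each $M<\infty$ the processes $Y^\sigma$ with $\|\sigma\|\le M$ have continuous versions, and their laws form a tight family on $\Omega$.
\end{lemma}
\begin{proof}
Let $(f_k)$ be an orthonormal basis of $H$. By Hypothesis \ref{H}(ii) there are numbers $1\le m_k\to\infty$ such that
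\[\sum_km_k^2\int_0^Tt^{-2\delta}|Q^{1/2}S^*(t)f_k|^2\,dt<\infty.\]
Define a compact operator by $Jf_k=m_k^{-1}f_k$. The factorization formula \cite{DZ} gives
\[Y^\sigma_t=\frac{\sin\pi\delta}{\pi}\int_0^t(t-s)^{\delta-1}S(t-s)JU_s\,ds,\]
where
\[U_s=\int_0^s(s-r)^{-\delta}J^{-1}S(s-r)Q^{1/2}\sigma_r\,dW_r.\]
Fix $p>1/\delta$. By the Burkholder inequality $\E\int_0^T|U_s|^pds\le CM^p$. The function $S(t)J$ is norm continuous and its values are compact. Hence $t^{\delta-1}S(t)J$ is a limit in $L^{p/(p-1)}(0,T;\mathcal L(H))$ of finite sums of finite rank operators multiplied by smooth scalar functions. By the Arzel\`a-Ascoli theorem, convolution with this kernel is a compact operator from $L^p(0,T;H)$ to $\Omega$, and the lemma follows.
\end{proof}
\begin{lemma}\label{exist}
Assume that $a(t,\cdot)$ is norm continuous for each $t$. Then every $\mathcal M_a(s,x)$ is nonempty. If each of these sets has a single element $P_{s,x}$, then $P_{s,x}$ is weakly continuous in $(s,x)$.
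\end{lemma}
\begin{proof}
Consider the Euler approximations, in which $a(t,X_t)$ is replaced by $a(t,X_{[nt]/n})$. Their laws are tight by Lemma \ref{tight}. The functionals $M^e_t$ are continuous on $\Omega$ and have uniformly bounded moments. By dominated convergence, the functionals defining the quadratic variations converge uniformly on compact subsets of $\Omega$. Hence every limit point belongs to $\mathcal M_a(s,x)$. The same argument applies to $P_{s_n,x_n}$ when $(s_n,x_n)\to(s,x)$.
\end{proof}

\subsection{Finite Dimensional Approximation}\label{approx}
Let $-\Lambda$ be the generator of $(S_Q(t))$, so that $\Lambda=\Lambda^*\ge0$. Choose increasing finite dimensional subspaces $E_n\subset\dom(\Lambda)$ whose union is a core for $\Lambda$. Let $\pi_n$ be the orthogonal projection on $E_n$ and let $\Lambda_n=\pi_n\Lambda|_{E_n}$. By the Trotter-Kato theorem,
\begin{equation}\label{tk}
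e^{-t\Lambda_n}\pi_ng\to S_Q(t)g,\quad g\in H,\ t\ge0.
\end{equation}
Put $\xi^n_t=\int_0^te^{-(t-s)\Lambda_n}\pi_n\sigma_s\,dW_s$. Since $Q^{1/2}S^*(t)=S_Q(t)Q^{1/2}$, the It\^o isometry and (\ref{tk}) give, for $e\in H$ and $r\ge0$,
\begin{equation}\label{conv}
\la\xi^n_t,e^{-r\Lambda_n}\pi_nQ^{1/2}e\ra\to\la Y^\sigma_t,S^*(r)e\ra\quad\text{in mean square}.
\end{equation}

Accordingly, we will prove dimension free estimates for the equation
\begin{equation}\label{fd}
d\xi=-\Lambda\xi\,dt+\sigma\,dW,\quad\xi_0=0,
\end{equation}
in $\mathbb R^d$. In this context $\Lambda$ is a nonnegative symmetric matrix, $\sigma$ is bounded and progressively measurable, and $a_t=\sigma_t\sigma_t^*$. We compare $\xi$ with an independent solution $\zeta$ of (\ref{fd}) whose diffusion matrix $a_0(t)\ge\kappa_0I$ is deterministic. Let $\gamma_t=N(0,c_t)$ be the law of $\zeta_t$. We have $c_t\ge\kappa_0\int_0^te^{-2s\Lambda}ds$, and $y/(1-e^{-y})\le1+y$ for $y>0$. Therefore
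\begin{equation}\label{key}
c_t^{-1}\le\kappa_0^{-1}\left(t^{-1}I+2\Lambda\right).
\end{equation}
This is where symmetry enters; compare the proof of Theorem 4.8 in \cite{CG}. Finally, for $0<\epsilon<1$ the regularized process
\begin{equation}\label{reg}
\xi^\epsilon=\sqrt{1-\epsilon}\,\xi+\sqrt\epsilon\,\zeta
\end{equation}
is again of the form (\ref{fd}), with diffusion matrix $a_t^\epsilon=(1-\epsilon)a_t+\epsilon a_0(t)$.

\section{ABSOLUTE CONTINUITY AND EXISTENCE}
The following theorem is our substitute for Krylov's estimate.
\begin{theorem}\label{tent}
Let $\sigma$ be bounded and progressively measurable, with $a_t=\sigma_t\sigma_t^*\ge\kappa I$. Let $\mu_t$ be the law of $S(t)x+Y_t^\sigma$. Then
\begin{equation}\label{ent}
\int_0^T\Ent\big(\mu_t\,\big|\,N(S(t)x,Q_t)\big)\frac{dt}{\sqrt t}\le\frac1\kappa\int_0^T\E\|a_t-I\|_{HS}^2\frac{dt}{\sqrt t}.
\end{equation}
\end{theorem}
We differentiate the Wasserstein distance along the two evolutions, as in \cite{BGG}, and recover the entropy from the Monge-Amp\`ere equation, as in \cite{CE}. Two results on optimal transport are needed.
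\par\noindent
(T1) Let $p,q$ be positive probability densities on $\mathbb R^d$ with finite second moments. The optimal map from $p$ to $q$ is the gradient of a finite convex function $\phi$, and $p=q(D\phi)\det M$ a.e. Here $M\ge0$ is the absolutely continuous part of the distributional Hessian of $\phi$. See Theorems 2.12 and 4.8 of \cite{V}.
\par\noindent
(T2) Let $p_t,q_t$ be weakly continuous curves of such densities which solve continuity equations with velocities $v_t,w_t$. Assume that $\int(|v_t|^2p_t+|w_t|^2q_t)\,dx$ is locally integrable in $t$. Then the squared Wasserstein distance $\Delta(t)=W_2^2(p_t,q_t)$ is locally absolutely continuous, and for a.e. $t$
\[\Delta'(t)\le2\int\la x-D\phi_t(x),v_t(x)-w_t(D\phi_t(x))\ra\,p_t(x)\,dx.\]
See Sections 8.3 and 8.4 and Lemma 4.3.4 of \cite{AGS}.
\begin{proof}[Proof of Theorem \ref{tent}]
We first prove the corresponding inequality for (\ref{fd}), with $a_0=I$ and with $\gamma_t$ as the reference measure. By lower semicontinuity of entropy and Fatou's lemma it is enough to consider $\xi^\epsilon$. Note that $a^\epsilon\ge\kappa I$ and $\|a^\epsilon-I\|_{HS}\le\|a-I\|_{HS}$.

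Let $q_t$ and $g_t$ be the densities of $N(0,c_t)$ and $N(0,\epsilon c_t)$, and put
\[p_t(x)=\E\,g_t(x-\sqrt{1-\epsilon}\,\xi_t),\qquad B_t(x)=\E\left[a_t^\epsilon\,g_t(x-\sqrt{1-\epsilon}\,\xi_t)\right].\]
For $t>0$ these functions are smooth and bounded. The function $p_t>0$ is the density of $\xi^\epsilon_t$, and $\bar a=B_t/p_t$ is the conditional expectation of $a_t^\epsilon$ given $\xi_t^\epsilon$. By It\^o's formula, $p_t$ and $q_t$ solve continuity equations with the velocities
\[v_t(x)=-\Lambda x-\frac{\dv B_t(x)}{2p_t(x)},\qquad w_t(y)=-\Lambda y+\frac12c_t^{-1}y.\]
The Schwarz inequality gives $\int|\dv B_t|^2/p_t\le C\int|Dg_t|^2/g_t$, so (T2) applies on $(0,T]$. Fix $t$, drop it from the notation, and write $y=D\phi(x)$ and $h=x-y$. Then
\begin{equation}\label{dw}
\Delta'\le-2\int\la\Lambda h,h\ra p\,dx-\int\la h,\dv B\ra\,dx-\int\la h,c^{-1}y\ra p\,dx.
\end{equation}
We integrate the second term by parts, using cutoff functions. The error terms vanish in the limit, because $\|B\|\le Cp$ and $h\in L^2(p)$. Since $B$ and the singular part of the Hessian of $\phi$ are nonnegative, we obtain
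\[-\int\la h,\dv B\ra\,dx\le\int\big(\tr\bar a-\tr(\bar aM)\big)p\,dx.\]
Now $\tr(\bar aM)\ge d+\log\det\bar a+\log\det M$. Moreover, $r-1-\log r\le(r-1)^2/r$ for $r>0$, so $\tr\bar a-d-\log\det\bar a\le\kappa^{-1}\|\bar a-I\|_{HS}^2$. By Jensen's inequality,
\begin{equation}\label{ibp}
-\int\la h,\dv B\ra\,dx\le\frac1\kappa\E\|a_t-I\|_{HS}^2-\int\log\det M\;p\,dx.
\end{equation}
On the other hand, (T1) yields
\[\log\frac{p(x)}{q(x)}=\log\det M+\la h,c^{-1}y\ra+\frac12\la c^{-1}h,h\ra.\]
All these terms are integrable against $p$, which is bounded and has a finite second moment. Insert this identity and (\ref{ibp}) in (\ref{dw}), and use (\ref{key}) with $\kappa_0=1$. We find that
\[\Delta'(t)+\Ent(p_t|q_t)\le\frac1\kappa\E\|a_t-I\|_{HS}^2+\frac{\Delta(t)}{2t}.\]
Multiply by $t^{-1/2}$ and integrate. Since $0\le\Delta(t)\le Ct$, this proves the finite dimensional inequality.

To prove (\ref{ent}) we may assume that $x=0$. Let $\xi^n$ and $\zeta^n$ be the approximations of $Y^\sigma$ and $Y^I$ from Section \ref{approx}. Compression to $E_n$ preserves the bound $a_t\ge\kappa I$ and does not increase $\|a_t-I\|_{HS}$. Fix an orthonormal basis $(f_k)$ of $H$. By (\ref{conv}), the law of $(\la\xi_t^n,Q^{1/2}f_k\ra)_{k\le m}$ converges to the $m$-dimensional marginal of $\mu_t$, and similarly for $\zeta^n$. Relative entropy decreases under mappings, is jointly lower semicontinuous, and is the supremum of the entropies of these marginals. Hence
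\[\Ent(\mu_t|N(0,Q_t))\le\liminf_n\Ent\big(\operatorname{law}(\xi_t^n)\,\big|\operatorname{law}(\zeta_t^n)\big),\]
and Fatou's lemma completes the proof.
\end{proof}
\begin{corollary}\label{cex}
Assume that $\sup_{t,x}\|a(t,x)-I\|_{HS}<\infty$. Then every $\mathcal M_a(s,x)$ is nonempty. For every solution of (\ref{eq}) and a.e. $t$, the law of $X_t$ is absolutely continuous with respect to $N(S(t)x,Q_t)$.
\end{corollary}
\begin{proof}
The second assertion follows from (\ref{ent}). For the first we may take $s=0$. Let $m(dt,dz)=dt\,N(S(t)x,Q_t)(dz)$. The values of $a-I$ lie in the closed convex set
\[\{K=K^*:\ K\ge(\kappa-1)I,\ \|K\|_{HS}\le M\}\]
of Hilbert-Schmidt operators, for some $M$. Approximate $a-I$ in $L^2(m)$ by continuous functions and project them on this set. We obtain continuous coefficients $a_n$ with the same bounds, such that $\|a_n-a\|_{HS}\to0$ in $L^2(m)$.

Choose $P_n\in\mathcal M_{a_n}(0,x)$ by Lemma \ref{exist}. By Lemma \ref{tight} we may assume that $P_n\to P$. By (\ref{ent}) the measures $dt\,P_n(X_t\in dz)$ have densities $\rho_n$ with respect to $m$, and $\sup_n\int\rho_n\log\rho_n\,dm<\infty$. Hence these densities are uniformly integrable, and $dt\,P(X_t\in dz)$ has a density $\rho$. It follows that
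\[\lim_{l\to\infty}\limsup_{n\to\infty}\int\big(\|a_n-a_l\|_{HS}\,\rho_n+\|a-a_l\|_{HS}\,\rho\big)\,dm=0.\]
In the martingale identities for $P_n$ replace $a_n$ by the continuous coefficient $a_l$. Letting $n\to\infty$ and then $l\to\infty$ we obtain $P\in\mathcal M_a(0,x)$.
\end{proof}

\section{UNIQUENESS IN LAW}
Our main result is the following. Note that $a-I$ itself need not be a Hilbert-Schmidt operator.
\begin{theorem}\label{tsv}
Assume that for every $y\in H$
\[\lim_{x\to y}\ \sup_{t\le T}\|a(t,x)-a(t,y)\|_{HS}=0.\]
Then for every $(s,x)$ the set $\mathcal M_a(s,x)$ has exactly one element.
\end{theorem}
As in \cite{SV}, it will be derived by localization from a perturbation result. The smallness condition in that result is of the type introduced by Cordes \cite{Co} for elliptic equations.
\begin{theorem}\label{tco}
Let $a_0:[0,T]\to\mathcal L(H)$ be bounded and strongly Borel, with $a_0=a_0^*\ge\kappa_0I$. Assume that for some $\theta<1$
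\[\|a(t,x)-a_0(t)\|_{HS}\le\theta\kappa_0,\quad t\le T,\ x\in H.\]
Then every $\mathcal M_a(s,x)$ has at most one element. If $a_0=I$ and $\kappa_0=1$, it has exactly one.
\end{theorem}
Two estimates for equation (\ref{fd}) are needed first. Fix $\alpha\in(\theta,1)$, and for a scalar or operator valued function put
\[\|f\|_\alpha^2=\int_0^Tt^\alpha\int|f(t,z)|^2\,\gamma_t(dz)\,dt,\]
with the Hilbert-Schmidt norm in the latter case. Let $\mathcal T$ be the linear span of the functions
\begin{equation}\label{trig}
f(t,z)=\chi(t)\cos(\la z,e\ra+\vartheta),\quad\chi\in C[0,T].
\end{equation}
We use this class both on $[0,T]\times\mathbb R^d$ and on $[0,T]\times H$. By uniqueness of Fourier transforms, $\mathcal T$ separates finite signed Borel measures. Hence it is dense in $L^2$ of any finite Borel measure.

With the function (\ref{trig}) on $[0,T]\times\mathbb R^d$ we associate
\begin{equation}\label{u}
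u(t,z)=\int_t^T\chi(r)\cos(\la z,g_{r-t}\ra+\vartheta)\,e^{-\frac12\int_t^r\la a_0(s)g_{r-s},g_{r-s}\ra ds}\,dr,
\end{equation}
where $g_r=e^{-r\Lambda}e$, and we extend this definition to $\mathcal T$ by linearity. The function $u$ is smooth in $z$ with bounded derivatives and absolutely continuous in $t$. It satisfies
\[\partial_tu+\tfrac12\tr(a_0D^2u)-\la\Lambda z,Du\ra+f=0,\qquad u(T,\cdot)=0.\]
It\^o's formula, applied to $u(t,\xi_t)$ and to $u(t,\zeta_t)$, yields
\begin{equation}\label{duh}
\E\int_0^T\big(f(t,\xi_t)-f(t,\zeta_t)\big)dt=\frac12\E\int_0^T\tr\big((a_t-a_0(t))D^2u(t,\xi_t)\big)dt.
\end{equation}
The first lemma is a parabolic version of the case $p=2$ of Theorem 3.1 in \cite{CG}, for a process started from a point.
\begin{lemma}\label{meyer}
For $f\in\mathcal T$ we have $\|D^2u\|_\alpha\le\frac2{\alpha\kappa_0}\|f\|_\alpha$.
\end{lemma}
\begin{proof}
Put $v=Du$. All functions below are evaluated at $(t,\zeta_t)$. Differentiating the equation for $u$ and using It\^o's formula we get
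\[\frac d{dt}\E|v|^2=\E\left[\tr\big(a_0(D^2u)^2\big)+2\la\Lambda v,v\ra-2\la v,Df\ra\right].\]
Multiply by $t^\alpha$ and integrate by parts over $[0,T]$. The boundary terms vanish. Hence the finite quantity
\[\mathcal D=\int_0^Tt^\alpha\,\E\left[\|D^2u\|_{HS}^2+\kappa_0^{-1}\left(t^{-1}|v|^2+2\la\Lambda v,v\ra\right)\right]dt\]
satisfies
\[\alpha\kappa_0\mathcal D\le2\int_0^Tt^\alpha\,\E\la v,Df\ra\,dt.\]
Let $w=\la c_t^{-1}z,v\ra-\dv v$. Gaussian integration by parts gives
\[\E\la v,Df\ra=\E(fw),\qquad\E w^2=\E\la c_t^{-1}v,v\ra+\E\|D^2u\|_{HS}^2.\]
By (\ref{key}) we have $\|w\|_\alpha^2\le\mathcal D$. Thus $\alpha\kappa_0\mathcal D\le2\|f\|_\alpha\mathcal D^{1/2}$, and the lemma follows.
\end{proof}
\begin{lemma}\label{dens}
If $\|a_t-a_0(t)\|_{HS}\le\theta\kappa_0$, then for $f\in\mathcal T$
\[\left|\E\int_0^Tf(t,\xi_t)\,dt\right|\le\frac{\alpha C_0}{\alpha-\theta}\|f\|_\alpha,\qquad\text{where}\quad C_0^2=\int_0^Tt^{-\alpha}dt.\]
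\end{lemma}
\begin{proof}
It is enough to prove this for $\xi^\epsilon$, which satisfies the same assumption, and to let $\epsilon\to0$. Let $\rho_t$ be the density of $\xi^\epsilon_t$ with respect to $\gamma_t$. We show first that
\[N^2=\int_0^Tt^{-\alpha}\int\rho_t^2\,d\gamma_t\,dt\]
is finite. Let $\eta,\eta'$ be independent copies of $c_t^{-1/2}\xi_t$ and let $r=1-\epsilon$. By (\ref{reg}) and the semigroup property of the Mehler kernel,
\begin{align*}
\int\rho_t^2\,d\gamma_t&=(1-r^2)^{-d/2}\,\E\exp\frac{2r\la\eta,\eta'\ra-r^2(|\eta|^2+|\eta'|^2)}{2(1-r^2)}\\
&\le(1-r^2)^{-d/2}\left(\E e^{|\eta|^2/4}\right)^2.
\end{align*}
We have $a_s\le(1+\theta)a_0(s)$. Hence for $g\in\mathbb R^d$ the variable $\la\eta,g\ra$ is the terminal value of a martingale with quadratic variation at most $(1+\theta)|g|^2$, and so
\[\E e^{\la\eta,g\ra}\le e^{(1+\theta)|g|^2/2}.\]
Integrating in $g$ against $N(0,\frac12I)$ we get $\E e^{|\eta|^2/4}\le(2/(1-\theta))^{d/2}$. This bound does not depend on $t$, so $N<\infty$.

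Now (\ref{duh}), the Schwarz inequality and Lemma \ref{meyer} yield
\[\left|\E\int_0^Tf(t,\xi^\epsilon_t)\,dt\right|\le C_0\|f\|_\alpha+\frac{\theta\kappa_0}2N\|D^2u\|_\alpha\le\left(C_0+\frac\theta\alpha N\right)\|f\|_\alpha.\]
The supremum of the left hand side over $f\in\mathcal T$ with $\|f\|_\alpha\le1$ equals $N$. Since $N$ is finite, $N\le\alpha C_0/(\alpha-\theta)$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{tco}]
Existence for $a_0=I$ is Corollary \ref{cex}. By (M3) it remains to prove uniqueness of the one-time marginals, and after a shift of time we may take $s=0$.

Let $Z=Y^{\sqrt{a_0}}$ and let $\nu_t$ be the law of $Z_t$. On $[0,T]\times H$ define $\|\cdot\|_\alpha$ with $\nu_t$ in place of $\gamma_t$, and define $\|\cdot\|_{-\alpha}$ in the same way with the weight $t^{-\alpha}$. For $f$ given by (\ref{trig}) with $e\in H$, put $g_r=S_Q(r)Q^{1/2}e$ and
\begin{multline*}
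Gf(t,z)=-\int_t^T\chi(r)\cos(\la z,S^*(r-t)e\ra+\vartheta)\\
\times e^{-\frac12\int_t^r\la a_0(s)g_{r-s},g_{r-s}\ra ds}\,g_{r-t}\otimes g_{r-t}\,dr.
\end{multline*}
We extend $G$ to $\mathcal T$ by linearity.

Let $X$ be a solution of (\ref{eq}) and let $Y_t=X_t-S(t)x$. Then $Y=Y^\sigma$ with $\sigma_t=a^{1/2}(t,X_t)$. Let $\xi^n$ and $\zeta^n$ be the approximations of $Y$ and $Z$. Their diffusion matrices are compressions to $E_n$, so Lemmas \ref{meyer} and \ref{dens} apply with the same constants. Let $u_n$ be the function (\ref{u}) associated with $f(t,Q^{1/2}z)$, $z\in E_n$. By (\ref{tk}), (\ref{conv}) and dominated convergence,
\[D^2u_n(t,\xi_t^n)\to Gf(t,Y_t),\qquad D^2u_n(t,\zeta_t^n)\to Gf(t,Z_t)\]
in the Hilbert-Schmidt norm, in mean square with respect to $dt\otimes\mathbb P$. Similarly, $f(t,Q^{1/2}\xi_t^n)\to f(t,Y_t)$ and $f(t,Q^{1/2}\zeta_t^n)\to f(t,Z_t)$. Hence both lemmas and (\ref{duh}) pass to the limit.

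The first lemma becomes
\begin{equation}\label{G}
\|Gf\|_\alpha\le\frac2{\alpha\kappa_0}\|f\|_\alpha.
\end{equation}
By the second lemma and the Riesz theorem there is a function $\rho$ with $\|\rho\|_{-\alpha}<\infty$ such that the measures $dt\,\mathbb P(Y_t\in dz)$ and $\rho\,dt\,\nu_t(dz)$ agree on $\mathcal T$. Hence they are equal. Put $K(t,z)=a(t,S(t)x+z)-a_0(t)$. Then (\ref{duh}) becomes
\[\int_0^T\!\!\int f(\rho-1)\,d\nu_t\,dt=\frac12\int_0^T\!\!\int\tr(K\,Gf)\,\rho\,d\nu_t\,dt.\]
Let $\rho$ and $\rho'$ come from two solutions. Subtracting these identities and using (\ref{G}) we obtain
\[\left|\int_0^T\!\!\int f(\rho-\rho')\,d\nu_t\,dt\right|\le\frac\theta\alpha\|f\|_\alpha\|\rho-\rho'\|_{-\alpha},\quad f\in\mathcal T.\]
Since $\mathcal T$ is dense and $\theta<\alpha$, it follows that $\rho=\rho'$. Thus the marginals agree for a.e. $t$, and for all $t$ by continuity of paths.
\end{proof}
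\begin{proof}[Proof of Theorem \ref{tsv}]
Existence follows from Lemma \ref{exist}. Since $H$ is separable, it is covered by countably many open balls $B(y_i,r_i)$ such that
\[\|a(t,x)-a(t,y_i)\|_{HS}\le\kappa/2\quad\text{for}\quad|x-y_i|\le2r_i,\ t\le T.\]
Let $V_i=B(y_i,2r_i)$ and let $\Pi_i$ be the nearest point projection on its closure. Put $a_i(t,x)=a(t,\Pi_ix)$. We apply Lemma \ref{exist}, and Theorem \ref{tco} with $a_0(t)=a(t,y_i)$. They show that $\mathcal M_{a_i}(s,x)$ has a single element $P^i_{s,x}$, which is continuous in $(s,x)$. By (M2), every element of $\mathcal M_a(s,x)$ with $x\in V_i$ agrees with $P^i_{s,x}$ up to the exit time from $V_i$.

Let $i(x)$ be the least $i$ with $x\in B(y_i,r_i)$. Put $\tau_0=s$, and let $\tau_{n+1}$ be the first time after $\tau_n$ at which $X$ leaves $V_{i(X_{\tau_n})}$, or $T$ if there is no such time. By (M1) and induction, all elements of $\mathcal M_a(s,x)$ agree on each $\mathcal F_{\tau_n}$.

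The range of a continuous path is compact, so $i(\cdot)$ is bounded on it. Hence the increments $|X_{\tau_{n+1}}-X_{\tau_n}|$ are bounded away from zero as long as $\tau_{n+1}<T$. By uniform continuity, on every path $\tau_n=T$ for some $n$. Therefore the $\sigma$-fields $\mathcal F_{\tau_n}$ generate $\mathcal F_T$, which completes the proof.
\end{proof}
\begin{remark}
A drift $Q^{1/2}b(t,X)$ with bounded Borel $b$ may be added in Corollary \ref{cex} and in Theorems \ref{tsv} and \ref{tco}. Indeed, $a^{-1/2}b$ is bounded and, since $Q$ is injective, the Girsanov density is a functional of $X$. For Borel $a$ some restriction like that of Theorem \ref{tco} is necessary, as uniqueness can fail already in $\mathbb R^3$, see \cite{N}.
\end{remark}

\section{SHARPNESS OF THE HILBERT-SCHMIDT CONDITION}
In this section $H=\ell^2$ with the standard basis $(e_k)$, $Q=I$ and $Ae_k=-k^2e_k$. Then Hypothesis \ref{H}(ii) holds with $\delta<\frac14$. We write $\|\cdot\|_{(p)}$ for the Schatten norm of order $p$, so that $\|\cdot\|_{(\infty)}$ is the operator norm.

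If $a$ is constant and diagonal and $a-I$ is not Hilbert-Schmidt, then by Kakutani's theorem the law of $X_t$ is singular to $N(S(t)x,Q_t)$. Thus absolute continuity fails for $p>2$. We show that uniqueness fails as well.
\begin{theorem}\label{tnon}
Let $2<p\le\infty$, $0<\beta<\frac12-\frac1p$ and $\epsilon>0$. There is a diagonal, time independent coefficient $a\ge I$ such that
\[\|a(x)-I\|_{(p)}\le\epsilon,\qquad\|a(x)-a(y)\|_{(p)}\le\epsilon|x-y|^\beta,\]
and $\mathcal M_a(0,0)$ has more than one element.
\end{theorem}
\begin{proof}
We split the modes into blocks. The energy of each block will reveal its own diffusion coefficient and impose the same choice on the block below it.

Choose $r\in(\frac1p,\frac12)$ such that $\beta(\frac12+r)<r-\frac1p$. Put
\[n_j=2^j,\qquad\eta_j=n_j^{-r},\qquad t_j=2/n_j.\]
Let $P_j$ be the projection on the modes $n_j\le k<2n_j$ and let
\[R_j(x)=\frac2{n_j}\sum_{n_j\le k<2n_j}k^2x_k^2.\]
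Let $\phi_j$ be the continuous function of $R_j$ which equals $0$ for $R_j\le1+\frac13\eta_j$, equals $1$ for $R_j\ge1+\frac23\eta_j$, and is affine in between. For a large $j_0$ define
\[a(x)=I+\sum_{j\ge j_0}\eta_j\,\phi_{j+1}(x)P_j.\]
The function $R_j^{1/2}$ is a seminorm bounded by $(8n_j)^{1/2}|x|$. Hence
\[|\phi_j(x)-\phi_j(y)|\le\min\left(1,Cn_j^{1/2+r}|x-y|\right)\le C\left(n_j^{1/2+r}|x-y|\right)^\beta.\]
Since $\|P_j\|_{(p)}=n_j^{1/p}$, the choice of $r$ gives the required bounds on $a$ for large $j_0$.

Fix $i\in\{0,1\}$ and $J>j_0$. Let $a^{J,i}$ be obtained from $a$ by replacing $\phi_{j+1}$ with the constant $i$ for all $j\ge J$. The corresponding equation with $x=0$ is solved block by block, from the $J$-th downwards. Let $X$ be its solution. Let $Y$ be the Gaussian solution driven by the same $W$ with the constant coefficient $I+i\sum_{j\ge j_0}\eta_jP_j$. Consider the events
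\[G_j=\Big\{\sup_{t_j\le t\le T}|R_j(Y_t)-1-i\eta_j|\le\tfrac16\eta_j\Big\},\quad G_j'=\left\{R_j(X_{t_{j+1}}-Y_{t_{j+1}})\le e^{n_j}\right\}.\]
By the It\^o isometry $\E R_j(X_t-Y_t)\le1$, so $G_j'$ fails with probability at most $e^{-n_j}$.

To estimate $G_j$, put $N_t=R_j(Y_t)-\E R_j(Y_t)$. This variable is an average of $n_j$ independent terms and belongs to the second Wiener chaos, where all moments are comparable. Therefore, for every $q>2$,
\[\|N_t\|_{L^q}\le C_qn_j^{-1/2},\qquad\|N_t-N_s\|_{L^q}\le C_qn_j^{-1/2}\left(n_j^2|t-s|\right)^{1/2}.\]
Kolmogorov's criterion, applied on intervals of length $n_j^{-2}$, yields
\[\E\sup_{t\le T}|N_t|^q\le C_qn_j^{2-q/2}.\]
Moreover, $|\E R_j(Y_t)-1-i\eta_j|\le2e^{-4n_j}$ for $t\ge t_j$. Since $r<\frac12$, taking $q$ large we find that $G_j$ fails with probability at most $C/n_j$. We choose $j_0$ so large that $t_{j_0}<T$ and that, for every $J$, the event $G=\bigcap_{j_0\le j\le J}(G_j\cap G_j')$ has probability at least $\frac34$.

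We claim that a.s. on $G$
\begin{equation}\label{casc}
\phi_j(X_t)=i\quad\text{for}\quad t_j\le t\le T,\quad j_0\le j\le J.
\end{equation}
For $j=J$ this follows from $P_JX=P_JY$ and the definition of $G_J$. Assume that it holds for $j+1$. Then the stochastic integrands of $P_jX$ and $P_jY$ agree on $[t_{j+1},T]$, so after the time $t_{j+1}$ their difference evolves under $(S(t))$. Since $t_j-t_{j+1}=1/n_j$, the definition of $G_j'$ gives
\[R_j(X_t-Y_t)\le e^{-2n_j}e^{n_j}=e^{-n_j},\quad t\ge t_j.\]
Hence on $G_j$ we have $|R_j(X_t)-R_j(Y_t)|\le5e^{-n_j/2}\le\frac16\eta_j$, provided $j_0$ is large. It follows that $|R_j(X_t)-1-i\eta_j|\le\frac13\eta_j$, and (\ref{casc}) is proved.

Finally, let $J\to\infty$. By Lemma \ref{tight} the laws of $X$ have a limit point $P^i$. Since $a$ is continuous and $\|a^{J,i}-a\|_{(\infty)}\le\eta_J$, we have $P^i\in\mathcal M_a(0,0)$. The set $\{\phi_{j_0}(X_T)=i\}$ is closed in $\Omega$, so by (\ref{casc}) its $P^i$-measure is at least $\frac34$. Therefore $P^0\ne P^1$.
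\end{proof}
\begin{remark}
For $p=\infty$ the theorem shows that ellipticity and H\"older continuity in the operator norm, with an exponent below $\frac12$, do not imply uniqueness for the heat equation. We do not know the exact threshold for this exponent.
\end{remark}

\section{EXAMPLES}
\subsection{Example 1}
Let $H=L^2(0,1)$, let $A$ be the Dirichlet Laplacian and let $Q=I$. Consider the equation
\begin{equation}\label{she}
\partial_tu=\partial_r^2u+\dot W_1+g(u)\dot W_2,\qquad u(0)=x\in H,
\end{equation}
where $g:\mathbb R\to\mathbb R$ is bounded and Borel and $\dot W_1$ is a space-time white noise. The noise $\dot W_2$ is independent of $\dot W_1$, white in time, and has a spatial covariance kernel $q\in L^2((0,1)^2)$. One may take $q(r,r')=|r-r'|^{-\lambda}$ with $0<\lambda<\frac12$, which is not of trace class.

The martingale problem for (\ref{she}) corresponds to $a(u)=I+K(u)$, where $K(u)\ge0$ has the kernel $g(u(r))q(r,r')g(u(r'))$. In particular,
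\[\|K(u)\|_{HS}\le\|g\|_\infty^2\|q\|_{L^2}.\]
By Corollary \ref{cex} a solution exists for every $x$. The measures $N(S(t)x,Q_t)$ are here equivalent to $N(0,Q_\infty)$, see \cite{DZ}. Hence for a.e. $t$ the law of $u(t)$ has a density with respect to the invariant measure of the linear equation.

If $g$ is continuous, then $K$ is continuous in the Hilbert-Schmidt norm by dominated convergence. Theorem \ref{tsv} then gives uniqueness in law, whatever the modulus of continuity of $g$. If $g$ is only Borel, Theorem \ref{tco} gives uniqueness provided $\|g\|_\infty^2\|q\|_{L^2}<1$.

\subsection{Example 2}
Let $H=L^2(\mathbb R,e^{-k|r|}dr)$ and $A=\partial_r^2-m$, where $k,m>0$, and let $Q$ be the multiplication by $e^{-k|r|}$. This is the process in a chaotic environment of Section 6.2 in \cite{CG}. It is shown there that $Q^{1/2}(H)=L^2(\mathbb R)$ and that $(S_Q(t))$ is unitarily equivalent to the semigroup generated by $\partial_r^2-m$ on $L^2(\mathbb R)$. Thus $\Lambda$ has no eigenvectors. Moreover, the Ornstein-Uhlenbeck semigroup is not strong Feller. Nevertheless Hypothesis \ref{H} holds, since $\|S(t)Q^{1/2}\|_{HS}^2\le Ct^{-1/2}$.

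Consider (\ref{she}) on the whole line, with the additional term $-mu$ and with $q\in L^2(\mathbb R^2)$. Under the unitary map $Q^{1/2}:H\to L^2(\mathbb R)$ the coefficient $a$ is again $I+K(u)$. Therefore the existence and uniqueness statements of Example 1 hold without change, and for a.e. $t$ the law of $u(t)$ has a density with respect to $N(S(t)x,Q_t)$.

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{ABGS} L. Anzeletti, O. Butkovsky, M. Gerencs\'er and A. Shaposhnikov, Uniqueness for stochastic differential equations in Hilbert spaces with irregular drift, arXiv:2512.25003.
\bibitem{ABGP} S. R. Athreya, R. F. Bass, M. Gordina and E. A. Perkins, Infinite dimensional stochastic differential equations of Ornstein-Uhlenbeck type, Stochastic Process. Appl. 116 (2006), 381--406.
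\bibitem{BP} R. F. Bass and E. A. Perkins, On uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs, Electron. J. Probab. 17 (2012), no. 36.
\bibitem{BKR} V. I. Bogachev, N. V. Krylov and M. R\"ockner, Regularity of invariant measures: the case of non-constant diffusion part, J. Funct. Anal. 138 (1996), 223--242.
\bibitem{BGG} F. Bolley, I. Gentil and A. Guillin, Convergence to equilibrium in Wasserstein distance for Fokker-Planck equations, J. Funct. Anal. 263 (2012), 2430--2457.
\bibitem{CD} P. Cannarsa and G. Da Prato, Infinite-dimensional elliptic equations with H\"older-continuous coefficients, Adv. Differential Equations 1 (1996), 425--452.
\bibitem{CG} A. Chojnowska-Michalik and B. Goldys, Symmetric Ornstein-Uhlenbeck semigroups and their generators, Probab. Theory Related Fields 124 (2002), 459--486.
\bibitem{CE} D. Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, Arch. Ration. Mech. Anal. 161 (2002), 257--269.
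\bibitem{Co} H. O. Cordes, \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen, Math. Ann. 131 (1956), 278--312.
\bibitem{DFPR} G. Da Prato, F. Flandoli, E. Priola and M. R\"ockner, Strong uniqueness for stochastic evolution equations in Hilbert spaces perturbed by a bounded measurable drift, Ann. Probab. 41 (2013), 3306--3344.
\bibitem{DZ} G. Da Prato and J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, 2nd ed., Cambridge University Press, 2014.
\bibitem{GG} D. Gatarek and B. Goldys, On weak solutions of stochastic equations in Hilbert spaces, Stochastics Stochastics Rep. 46 (1994), 41--51.
\bibitem{H1} Y. Han, Exponential ergodicity of stochastic heat equations with H\"older coefficients, arXiv:2211.08242.
\bibitem{H2} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.
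\bibitem{Kr} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.
\bibitem{Ku} M. Kunze, On a class of martingale problems on Banach spaces, Electron. J. Probab. 18 (2013), no. 104.
\bibitem{N} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997), 537--549.
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem{V} C. Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.
\bibitem{Z} L. Zambotti, An analytic approach to existence and uniqueness for martingale problems in infinite dimensions, Probab. Theory Related Fields 118 (2000), 147--168.
\end{thebibliography}
\end{document}
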